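\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\title[Selection by the flat flow]{The selection made by the flat mean curvature flow at a conical singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the flat flow starting from a smooth closed hypersurface in $\R^n$, $3\le n\le 7$, whose evolution first becomes singular at a single conical point, where the level-set flow may fatten. We attach a real number $Z$ to the smooth part of the evolution and prove that, if $Z\ne0$, the flat flow is unique beyond the singular time: it is the outermost flow if $Z>0$ and the innermost one if $Z<0$. Either sign can be produced by a $C^1$-small change of the initial surface which preserves the singularity model. As a consequence, flat flows in $\R^3$ do not have the semigroup property, even when they are restarted while still smooth.
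\end{abstract}

\maketitle

\section{Introduction}

A closed hypersurface moving by mean curvature,
\beq\label{flow}
V_t=-H_{E_t}\qquad\text{on }\pa E_t,
\eeq
becomes singular in finite time, and there are several ways to continue it. Brakke's solutions \cite{Bra} exist for all times but need not be unique. The level-set solution \cite{CGG,ES} is unique, but it may fatten, that is, develop an interior. The fat region is then bounded by two different evolutions, the outermost and the innermost flow. Ilmanen and White \cite{IW} and Lee and Zhao \cite{LZ} have shown that this happens for some smooth closed initial hypersurfaces. The flat flows of \cite{ATW,LS} are the cluster points of an implicit time discretization. They are always evolutions of sets, so in the presence of fattening they have to make a choice.

Little is known about this choice. A flat flow agrees with the classical solution up to the first singular time \cite{ATW}. Afterwards it stays between the two extremal flows, and so it is unique if these coincide \cite{Cha,CDM}; see also \cite{DGS} for the relation with Brakke flows. When fattening does occur, the selection results we know of concern singular initial sets. Fusco, Julin and Morini \cite{FJM} proved that the flat flow, with any bounded forcing term, joins two tangent disks by a growing neck; tangent balls are treated in \cite{JN}. To our knowledge the flat flow has not been identified, or shown to be unique, in any case where the solution of \eqref{flow} from a smooth hypersurface fattens. In this paper we address three questions: which evolution is selected, whether the answer is dictated by the singularity, and whether the selection is compatible with restarting the flow.

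\subsection{Selection at a conical singularity}
Let $E_0\subset\R^n$ be a bounded smooth open set and let $M_t$, $0\le t<T$, be the classical solution starting from $M_0=\pa E_0$. We assume that it has a conical singularity at $(p,T)$, see Definition \ref{conical}. For $3\le n\le7$ the outermost flow $E_t^+$ and the innermost flow $E_t^-$ are smooth on some interval $(T,T')$, by a theorem of Chodosh, Daniels-Holgate and Schulze \cite{CDS}.

Let $\La=\pa_t-\Delta-|A|^2$ be the linearization of \eqref{flow} along $M_t$, where $\pa_t$ is the derivative along normal trajectories and $A$ is the second fundamental form. We define $v$ and $w$ by
\beq\label{vw}
\La v=-\tfrac12\,\pa_tH,\quad v(\cdot,0)=0,\qquad\qquad \La w=0,\quad w(\cdot,0)=1 .
\eeq
Thus $w$ is the response of the flow to a parallel displacement of $M_0$. We call $v$ the \emph{error field}, since $hv$ is the leading term of the error made by the scheme with time step $h$. We show in Proposition \ref{Zexists} that the limit
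\beq\label{Z}
Z(E_0):=\lim_{(x,t)\to(p,T),\ t<T}\ \frac{v(x,t)}{w(x,t)}
\eeq
exists and is finite. Its sign decides the selection.

\begin{theorem}\label{thm1}
Let $3\le n\le 7$, assume that the flow starting from $E_0$ has a conical singularity at $(p,T)$, and let $T'>T$ be such that both extremal flows are smooth in $(T,T')$. Let $(E^h_t)_t$ be any approximate flat flows starting from $E_0$. If $Z(E_0)>0$, then
\[
\lim_{h\to0}|E_t^h\,\Delta\, E_t^+|=0\qquad\text{for every }t\in[0,T').
\]
If $Z(E_0)<0$, the same holds with $E_t^-$ in place of $E_t^+$. In both cases the flat flow is unique in $[0,T')$.
\end{theorem}

The proof rests on the idea used in \cite{FJM} for the two disks. One follows, step by step, the distance between the discrete boundary and a barrier, and estimates its variation by the Euler--Lagrange equation at a closest point. Here the barrier is itself singular, and crossing the singularity costs a distance of order $\sqrt h$, whereas the scheme has only gained a distance of order $h$ during the smooth evolution. What saves the argument is that the instability of the singularity amplifies this gain beyond $\sqrt h$ near $p$, before the discretization breaks down. We therefore work with a distance weighted in space and time, in the spirit of Ilmanen's localized avoidance principle (see \cite{CCMS}). The dominant role of the positive unstable mode at a conical singularity is known from \cite{CCMS,SX}.

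\subsection{Both extremal flows are selected}
The case of the two disks might suggest that the scheme always prefers the same side, or at least that its choice can be read off from the singularity. Neither is true.

\begin{theorem}\label{thm2}
Let $E_0$ be as in Theorem \ref{thm1}, with no assumption on $Z(E_0)$. There are smooth sets $F_0$ and $G_0$, with boundaries arbitrarily close to $\pa E_0$ in $C^1$, whose flows have a conical singularity at the same point $(p,T)$, modelled on the same self-shrinker, and such that
\[
Z(F_0)>0>Z(G_0).
\]
\end{theorem}

In particular Theorem \ref{thm1} applies to a $C^1$-dense subset of the initial sets which lead to a given conical singularity. The deterministic selection found here may be compared with the one obtained for special planar configurations by adding a small noise \cite{DLN,SY}. We do not determine the flat flow when $Z(E_0)=0$, and we do not know whether $C^1$ can be replaced by $C^\infty$ in Theorem \ref{thm2}.

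\subsection{Failure of the semigroup property}
The number $Z$ depends on the whole history of the surface. Applying this observation to the examples of \cite{IW} we obtain the following.

\begin{theorem}\label{thm3}
There exist a bounded smooth set $E_0\subset\R^3$ with connected boundary and times $0<t_*<T<T'$ with the following properties. The flat flow $(E_t)_t$ starting from $E_0$ is unique in $[0,T')$ and smooth in $[0,T)$. The flat flow $(\tilde E_t)_{t\ge t_*}$ starting from $E_{t_*}$ at time $t_*$ is also unique in $[t_*,T')$. However, $E_t$ is the innermost flow, $\tilde E_t$ is the outermost one, and
\[
|E_t\,\Delta\,\tilde E_t|>0\qquad\text{for every }t\in(T,T').
\]
\end{theorem}

\section{Notation and preliminary results}

Throughout the paper $3\le n\le7$. The signed distance $\bar d_E$ is negative inside $E$, and the mean curvature is positive on balls. For a hyperplane $P$ we write $\Delta_Pg$ for the trace of $\nabla^2g$ on $P$. If $g$ is defined in $\R^n\times\R$, then $g_t$ is its partial derivative in time. The positive constants $c,C$ may depend on the smooth flow, but never on $h$.

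Given $h>0$, set $E^{h,0}=E_0$ and let $E^{h,k+1}$ be any minimizer of
\[
P(E)+\frac1h\int_E\bar d_{E^{h,k}}\,dx ,
\]
identified with its points of density one. The \emph{approximate flat flow} is $E_t^h=E^{h,\lfloor t/h\rfloor}$, and a \emph{flat flow} is an $L^1$ cluster point of these as $h\to0$. Since $n\le7$, the sets $E^{h,k+1}$ are open and of class $C^{2,\alpha}$, and
\beq\label{euler}
\bar d_{E^{h,k}}=-h\,H_{E^{h,k+1}}\qquad\text{on }\pa E^{h,k+1}.
\eeq
Moreover, see \cite{LS} or \cite[Section 2]{FJM},
\beq\label{step}
|\bar d_{E^{h,k}}|\le C_1\sqrt h\qquad\text{in }E^{h,k+1}\Delta E^{h,k}.
\eeq

Let $u$ be the viscosity solution of the level-set equation for \eqref{flow} with initial datum $\bar d_{E_0}$. The outermost and the innermost flow are $E_t^+=\{u(\cdot,t)\le0\}$ and $E_t^-=\{u(\cdot,t)<0\}$. The next statement is a consequence of the convergence of the level-set version of the scheme \cite{Cha}, \cite[Theorem 1.4]{CDM}.

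\begin{proposition}\label{between}
The sets $E^h_t$ stay in a fixed ball. For every $t$, a compact subset of $E_t^-$ is contained in $E^h_t$, and a compact subset of $\R^n\setminus E_t^+$ is disjoint from $E_t^h$, provided $h$ is small.
\end{proposition}

\begin{definition}\label{conical}
The flow $(M_t)_{t<T}$ has a \emph{conical singularity} at $(p,T)$ if $p$ is the only singular point at the first singular time $T$ and, as $\lambda\to\infty$, the flows $\lambda(M_{T+t/\lambda^2}-p)$ converge to $\sqrt{-t}\,\Sigma$, smoothly and with multiplicity one on compact subsets of $(\R^n\times(-\infty,0])\setminus\{(0,0)\}$. Here $\Sigma$ is a non-flat embedded self-shrinker, smoothly asymptotic to a smooth cone, and the limit at $t=0$ is this cone.
\end{definition}

By \cite{CS} the convergence holds as soon as one tangent flow at $(p,T)$ is such a shrinker with multiplicity one. We set
\[
\rho(x,t)=\big(|x-p|^2+|t-T|\big)^{1/2}.
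\]

\begin{proposition}\label{outer}
Assume that the flow has a conical singularity at $(p,T)$.
\begin{itemize}
\item[(i)] There is $T'>T$ such that $\pa E_t^\pm$ are smooth solutions of \eqref{flow} for $t\in(T,T')$. As $t\downarrow T$, the surfaces $(t-T)^{-1/2}(\pa E_t^\pm-p)$ converge locally smoothly to the two extremal expanders of the cone. The level-set flow fattens at time $T$ if and only if that of the cone fattens, and then $|E_t^+\setminus E_t^-|>0$ for all $t>T$ close to $T$.
\item[(ii)] Let $T''<T'$ and let $d(\cdot,t)$ be the signed distance from one of the sets $E_t^\pm$. There is $c_1>0$ such that, if $t\le T''$, $d(y,t)=0$ and $s=\rho(y,t)>0$, then $d$ is smooth in $B_{c_1s}(y)\times[(t-c_1^2s^2)_+,t]$, and there
\beq\label{dbounds}
|\pa_t^i\nabla^jd|\le C_{ij}\,s^{1-2i-j}.
\eeq
Moreover $|d(x,t)-d(x,t')|\le C|t-t'|^{1/2}$ for all $x$ and all $t,t'\le T''$.
\end{itemize}
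\end{proposition}

\begin{proof}
Part (i) is \cite[Theorems 1.1--1.3]{CDS}. For $t\le T$, \eqref{dbounds} follows from Definition \ref{conical}. For $t>T$ and $|y-p|\le R\sqrt{t-T}$, with $R$ fixed, it follows from (i). In the remaining region, for $R$ large, it follows from the local regularity theorem \cite{Wh}, since the extremal flows are supports of unit-regular Brakke flows starting from the area measure of $M_T$ \cite[Section 2]{CDS}. The last estimate holds because the normal velocity is at most $C|t-T|^{-1/2}$.
\end{proof}

We recall some standard identities. If $d$ is smooth near $(x,t)$ and $y$ is the projection of $x$ on the evolving surface, then
\beq\label{dident}
(d_t-\Delta d)(x,t)=d(x,t)\,|A(y,t)|^2+O(d^2|A|^3),\qquad d_{tt}(y,t)=\pa_tH(y,t).
\eeq
The second one is obtained by differentiating $d_t(x,t)=H(y,t)$. For the restriction of an ambient function $g$ to the flow, with unit normal $\nu$,
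\beq\label{ambient}
\La g=g_t-\Delta_{\nu^\perp}g-|A|^2g .
\eeq
Solutions of $\La y=0$ are called \emph{Jacobi fields}.

The shrinker $\Sigma$ is connected. The operator $L_\Sigma=\Delta-\frac12z\cdot\nabla+|A|^2+\frac12$ is self-adjoint in $L^2(\Sigma,e^{-|z|^2/4})$ and has an orthonormal basis of eigenfunctions $L_\Sigma\psi_i=\mu_i\psi_i$, with $\mu_1>\mu_2\ge\dots\to-\infty$ and $\psi_1>0$, see \cite[Section 2]{LZ}. Since $L_\Sigma H=H$ and $H$ changes sign by \cite[Theorem 0.17]{CM}, we have $\mu_1>1$. On the flow $\sqrt{-t}\,\Sigma$,
\beq\label{selfsim}
\La\Big[(-t)^{-b/2}\psi\Big(\frac{x}{\sqrt{-t}}\Big)\Big]=-(-t)^{-b/2-1}\Big(L_\Sigma-\frac{b+1}2\Big)\psi .
\eeq

\section{Jacobi fields near a conical singularity}

Let $\M$ be the space-time track of $(M_t)_{0\le t\le T}$ with the point $(p,T)$ removed. On $\M$ we have $|A|\le C\rho^{-1}$ and $|\pa_tH|\le C\rho^{-3}$. The parabolic boundary of $\M\cap\{\rho\le r\}$ is contained in $\{\rho=r\}$, a fact we use whenever we apply the maximum principle in this set. We also note that if $\sigma=|x-p|^2+2n(t-T)+\mathrm{const}$ and $b>0$, then for every hyperplane $P$
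\beq\label{sigma}
(\sigma^{-b/2})_t-\Delta_P\,\sigma^{-b/2}\le-b\,\sigma^{-b/2-1}\qquad\text{where }\sigma>0,
\eeq
because $\sigma_t-\Delta_P\sigma=2$ and $\sigma\mapsto\sigma^{-b/2}$ is convex and decreasing.

The first lemma expresses the instability of the singularity. The important point is that $b>1$.

\begin{lemma}\label{Psi}
There are $b\in(1,2)$, $R_0\in(0,\sqrt{T/2})$ and a positive smooth function $\Psi$ on $(\R^n\times(-\infty,T])\setminus\{(p,T)\}$, parabolically homogeneous of degree $-b$ about $(p,T)$, such that
\[
\La\Psi\le-c\rho^{-b-2}\qquad\text{on }\M\cap\{\rho\le R_0\}.
\]
\end{lemma}

\begin{proof}
Translate $(p,T)$ to the origin. By \eqref{ambient}, homogeneity and Definition \ref{conical}, it suffices to prove the inequality on the flow $\sqrt{-t}\,\Sigma$.

Choose a bounded smooth domain $\Omega\subset\Sigma$, containing $\Sigma\cap\bar B_{2\sqrt n}$, so large that the first Dirichlet eigenfunction $\eta>0$ satisfies $L_\Sigma\eta=\mu\eta$ with $\mu>1$. Fix $b\in(1,2)$ with $\mu':=(b+1)/2<\mu$. The function $\psi=\eta e^{-\eps/\eta}$, extended by zero, is smooth on $\Sigma$, and in $\Omega$
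\[
(L_\Sigma-\mu')\psi=e^{-\eps/\eta}\Big[(\mu-\mu')\eta+\eps\big(\mu-|A|^2-\tfrac12\big)+\frac{\eps^2|\nabla\eta|^2}{\eta^3}\Big].
\]
The bracket is positive where $\eta\ge C\eps$. Where $\eta\le C\eps$ its last term is at least $c/\eps$, by Hopf's lemma. Hence $(L_\Sigma-\mu')\psi>0$ in $\Omega$ for $\eps$ small. Extend $\psi$ to a nonnegative function in $C_c^\infty(\R^n)$.

Let $\Psi_0$ be any positive smooth function, homogeneous of degree $-b$, which equals $(|x|^2+2nt)^{-b/2}$ where $|x|^2\ge-4nt$. In this region $\La\Psi_0\le-c\rho^{-b-2}$ by \eqref{sigma}. By \eqref{selfsim}, $\Psi=\Psi_0+\lambda(-t)^{-b/2}\psi(x/\sqrt{-t})$ has the required property for $\lambda$ large.
\end{proof}

The maximum principle gives $w\ge1$, and comparison with $\Psi$ then gives
\beq\label{wlower}
w\ge c\rho^{-b}\qquad\text{on }\M .
\eeq
For an upper bound let $|A|^2\le C_A\rho^{-2}$, $k=2C_A$, $\lambda=8(k+1)$ and $\omega=|x-p|^2+\lambda(T-t)$. Since $|\nabla\omega|^2\le4\omega$ and $\omega\le\lambda\rho^2$,
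\[
\La\,\omega^{-k}\ge\big[k(\lambda-4(k+1))-C_A\lambda\big]\omega^{-k-1}=0 .
\]
Therefore $w\le C\rho^{-2k}$, so that $w$ extends smoothly to $t=T$ away from $p$, and for $r^2<T$
\beq\label{wupper}
w\le C\,(r/\rho)^{2k}\max_{\rho=r}w\qquad\text{on }\M\cap\{\rho\le r\}.
\eeq

The next lemma is a boundary Harnack principle at the singular point.

\begin{lemma}\label{harnack}
If $y$ is a smooth Jacobi field on $M_t$, $t_0\le t<T$, then $y/w$ has a finite limit at $(p,T)$.
\end{lemma}

\begin{proof}
The quotient $q=y/w$ solves $\pa_tq=\Delta q+2\nabla\log w\cdot\nabla q$. Hence it is bounded, $y$ extends smoothly to $t=T$ away from $p$, and the extrema of $q$ on $\{\rho\le r\}$ are attained on $\{\rho=r\}$. Let $q^-\le q^+$ be their limits as $r\to0$, and suppose that $q^-<q^+$.

Let $X_j$ maximize $w$ on $\M\cap\{\rho\ge1/j\}$. By \eqref{wlower}, $r_j:=\rho(X_j)\to0$. Rescale the flow by $1/r_j$ about $(p,T)$ and divide $w$ and $y$ by $w(X_j)$. By the choice of $X_j$ and \eqref{wupper}, the rescaled functions are bounded by $C\max\{1,\rho^{-2k}\}$. A subsequence converges locally smoothly, up to $t=0$ away from the origin, to Jacobi fields $w_\infty\ge0$ and $y_\infty$ on $\sqrt{-t}\,\Sigma$, and $w_\infty=1$ at a point of $\{\rho=1\}$.

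The Jacobi fields $q^+w_\infty-y_\infty$ and $y_\infty-q^-w_\infty$ are nonnegative, and each of them vanishes at some point of $\{\rho=1\}$. Since $\Sigma$ is connected, the strong maximum principle shows that both vanish for $t<-1$. So does $w_\infty$, because $q^-<q^+$. On each interval $[-2,t']$ with $t'<0$ the flow is complete with bounded curvature and $w_\infty$ is bounded. Uniqueness for the Cauchy problem gives $w_\infty=0$ for $t<0$, hence also for $t=0$, a contradiction.
\end{proof}

We say that a flow $(N_t)_t$ is \emph{$\eps$-close} to $(M_t)_t$ on a time interval if there $N_t$ is the normal graph over $M_t$ of a function $\varphi$ with $\sum_{j\le4}\rho^{j-1}|\nabla^j\varphi|\le\eps$.

\begin{proposition}\label{Zexists}
The limit \eqref{Z} exists and is finite. Moreover there are $\eps_*,C_*>0$ with the following property. Let a flow start at a time smaller than $T/2$, have a conical singularity at $(p,T)$ and be $\eps_*$-close to $(M_t)_t$ on $[T/2,T)$. If its error field is larger than $C_*$ everywhere at time $T/2$, then its number $Z$ is positive. If it is smaller than $-C_*$, then $Z$ is negative.
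\end{proposition}

\begin{proof}
By \eqref{wlower}, $|\pa_tH|\le C(T-t)^{(b-3)/2}w$, and this power is integrable since $b>1$. Given $t_0<T$, let $y$ be the Jacobi field which equals $v$ at time $t_0$. Since $\La(a(t)w)=a'(t)w$, the maximum principle yields
\beq\label{tail}
|v-y|\le C(T-t_0)^{(b-1)/2}\,w\qquad\text{for }t_0\le t<T .
\eeq
By Lemma \ref{harnack}, $v/w$ is bounded and its oscillation at $(p,T)$ is at most $C(T-t_0)^{(b-1)/2}$. Letting $t_0\to T$ proves the first claim.

If $\eps_*$ is small, the bounds $\La\Psi\le0$ on $\{\rho\le R_0\}$ and $|\pa_tH|\le C\rho^{-3}$ hold for all the flows in the statement, with the same $\Psi$, $R_0$ and $C$. On such a flow the Jacobi field $\tilde w$ with $\tilde w(\cdot,T/2)=1$ satisfies \eqref{wlower} with a uniform constant. Arguing as for \eqref{tail} we obtain, with a uniform $C_*$,
\[
\big(\min v(\cdot,T/2)-C_*\big)\tilde w\le v\le\big(\max v(\cdot,T/2)+C_*\big)\tilde w\qquad\text{for }t\ge T/2 .
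\]
Since $\tilde w/w$ is bounded from below by a positive constant, the second claim follows.
\end{proof}

\section{Discrete barriers and proof of Theorem \ref{thm1}}

We fix $T''\in(T,T')$ and write $d(\cdot,t)$ for the signed distance from $E_t^+$. The quantities $H$, $A$ and $\La$ now refer to $\pa E_t^+$. Our barriers are the sets $\{d<g\}$ for suitable small functions $g$. The following lemma describes what happens at the first step where such a barrier fails.

\begin{lemma}\label{onestep}
There are positive constants $L,C_2,\delta_0$ such that the following holds. Let $t=(k+1)h\le T''$, let $g$ be smooth and bounded on $\R^n\times[t-h,t]$ with $|\nabla g|\le\frac12$ and $|g_t|\le h^{-1/2}$, and set $U=d-g$. Assume that
\[
\{U(\cdot,t-h)<0\}\subset E^{h,k},\qquad \{U(\cdot,t)<0\}\not\subset E^{h,k+1}.
\]
Let $x$ minimize $U(\cdot,t)$ in $\R^n\setminus E^{h,k+1}$, let $y\in\pa E_t^+$ be a point closest to $x$, and set $m=-U(x,t)>0$ and $s=\rho(y,t)$. Let $\lambda\ge0$ be such that $\{U(\cdot,t-h)<\lambda\}\cap B_{L\sqrt h}(x)\subset E^{h,k}$.
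\begin{itemize}
\item[(i)] We have $m+\lambda\le C_2\sqrt h$.
\item[(ii)] Suppose that $s\ge L\sqrt h$, $|x-y|\le c_1s/2$ and $|\pa_t^i\nabla^jg|\le\delta s^{1-2i-j}$ in $B_{c_1s}(y)\times[t-h,t]$ for $i+j\le4$, where $\delta\le\delta_0$. Then
\[
\La g(y,t)+\tfrac h2\,\pa_tH(y,t)\ge-C_2\big(\delta^2s^{-1}+h^2s^{-5}\big).
\]
\item[(iii)] Suppose that $s\ge L\sqrt h$, $d(x,t)\ge0$ and $|\pa_t^i\nabla^jg|\le\delta_0s^{1-2i-j}$ in $B_{c_1s}(x)\times[t-h,t]$ for $1\le i+j\le4$. Then for some hyperplane $P$
\[
\frac{\lambda}{4h}-(g_t-\Delta_Pg)(x,t)\le C_2\big(|\nabla g(x,t)|^2s^{-1}+hs^{-3}\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $L>C_1$. By \eqref{step} there is $x'\notin E^{h,k}$ with $|x'-x|\le C_1\sqrt h$, and so $U(x',t-h)\ge\lambda$. Since $U$ is Lipschitz in space and changes by at most $C\sqrt h$ in one time step, (i) follows with a constant independent of $L$.

Now let $s\ge L\sqrt h$. In case (ii) set $\Phi=U$. In case (iii) set
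\[
\Phi(z,t')=d(z-x+y,t')+|x-y|-g(z,t').
\]
In both cases $\Phi$ is smooth in $B_{c_1s/2}(x)\times[t-h,t]$, its derivatives satisfy bounds like \eqref{dbounds}, and $\frac12\le|\nabla\Phi|\le2$. Moreover $\Phi(x,t)=-m$ and $\Phi\ge U$, because $d$ is $1$-Lipschitz. Let $\mathbf n=\nabla\Phi/|\nabla\Phi|$ and let $D(\cdot,t')$ be the signed distance, near $x$, from $\{\Phi(\cdot,t')<-m\}$.

By the choice of $x$, the set $\{\Phi(\cdot,t)<-m\}$ is locally contained in $E^{h,k+1}$. Thus $x\in\pa E^{h,k+1}$ and $H_{E^{h,k+1}}(x)\le\operatorname{div}\mathbf n(x,t)$. On the other hand $E^{h,k}$ locally contains $\{\Phi(\cdot,t-h)<\lambda\}$, and hence $\{D(\cdot,t-h)<(m+\lambda)/2\}$. If $L$ is large, then by (i) only points of $B_{L\sqrt h}(x)\cap B_{c_1s/2}(x)$ are relevant, and we get $\bar d_{E^{h,k}}(x)\le D(x,t-h)-(m+\lambda)/2$. From \eqref{euler} and Taylor's formula we deduce that, at $(x,t)$,
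\[
-h\operatorname{div}\mathbf n\le-hD_t+\frac{h^2}2D_{tt}+Ch^3s^{-5}-\frac{m+\lambda}2 .
\]
Since $|\nabla\Phi|D_t=\Phi_t$ and $|\nabla\Phi|\operatorname{div}\mathbf n=\Delta_{\mathbf n^\perp}\Phi$ at this point,
\beq\label{test}
\Phi_t-\Delta_{\mathbf n^\perp}\Phi+\frac{m+\lambda}{4h}\le|\nabla\Phi|\,\frac h2D_{tt}+Ch^2s^{-5}.
\eeq
We also have
\beq\label{split}
\Phi_t-\Delta_{\mathbf n^\perp}\Phi=(d_t-\Delta d)+\nabla^2d(\mathbf n,\mathbf n)-(g_t-\Delta_{\mathbf n^\perp}g),
\eeq
where the derivatives of $d$ are evaluated at $x$ in case (ii) and at $y$ in case (iii). Since $\nabla^2d\,\nabla d=0$, we have $|\nabla^2d(\mathbf n,\mathbf n)|\le C|\nabla g|^2s^{-1}$.

In case (iii), $d_t-\Delta d$ vanishes at $y$ and $|D_{tt}|\le Cs^{-3}$. The claim follows from \eqref{test} and \eqref{split}.

In case (ii), $d(x,t)=g(x,t)-m$, so that $|x-y|\le\delta s+m$, and $|\mathbf n-\nabla d|\le C\delta$. By \eqref{dident}, \eqref{ambient} and \eqref{split},
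\[
\Phi_t-\Delta_{\mathbf n^\perp}\Phi=-\La g(y,t)+O\big(\delta^2s^{-1}+ms^{-2}\big).
\]
The surfaces $\{\Phi=-m\}$ are normal graphs over $\pa E^+_{t'}$, of size $O(\delta+m/s)$ after rescaling by $1/s$. Hence $|\nabla\Phi|D_{tt}=\pa_tH(y,t)+O\big((\delta+m/s)s^{-3}\big)$ by \eqref{dident}. We insert these expansions in \eqref{test}. For $L$ large the errors containing $m$ are absorbed by $m/(4h)$, while $\delta hs^{-3}\le\delta^2s^{-1}+h^2s^{-5}$. This proves (ii).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
Assume that $Z=Z(E_0)>0$. We prove that for $h$ small
\beq\label{goal}
\{d(\cdot,kh)<-Ch\}\subset E^{h,k}\qquad\text{whenever }kh\le T''.
\eeq
Together with Proposition \ref{between} this gives the result, since $|\pa E^+_t|=0$ and $T''$ is arbitrary. The case $Z<0$ follows by passing to the complements of all sets. Indeed this leaves \eqref{euler}, \eqref{step} and $w$ unchanged, reverses the sign of $H$ and $v$, and exchanges the two extremal flows.

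\medskip
\emph{Step 1: choice of the constants.} Set $\gamma=Z/5$ and
\[
\varphi=v-\gamma(2+t/T)\,w,\qquad\text{so that}\qquad\La\varphi+\tfrac12\pa_tH=-\gamma w/T .
\]
By \eqref{wlower} we can fix $a>0$ with $a\Psi\le\gamma w/4$ on $\M$. Define
\[
r=\big(\sqrt h/|\log h|\big)^{1/b},\qquad \sigma=|x-p|^2+2n(t-T)+4nr^2 .
\]
Since $b>1$, we have
\beq\label{scales}
hr^{-b}=\sqrt h\,|\log h|,\qquad \sqrt h\,|\log h|^3/r\to0\quad\text{as }h\to0 .
\eeq
For $t\ge T-r^2$ the function $\sigma$ is comparable with $\rho^2+r^2$. Hence there is $a'\in(0,a]$, independent of $h$, such that $a'\sigma^{-b/2}\le a\Psi$ for $T-r^2\le t<T$.

Choose $R>0$ so small that $v\ge4\gamma w$ on $\M\cap\{\rho\le4R\}$, and that at the points of the flow with $\rho\le2R$
\beq\label{inner}
\La G+\tfrac12|\pa_tH|\le-c\rho^{-b-2}
\eeq
for each of the following functions $G$:
\begin{itemize}
\item $G=a\Psi$, at the points with $t<T$;
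\item $G=a''\sigma^{-b/2}$ with $a''\in[a'/2,a']$, at the points with $t\ge T-r^2$ and $\rho\ge r$.
\end{itemize}
This is possible by Lemma \ref{Psi}, \eqref{sigma} and $|\pa_tH|\le C\rho^{-3}$, again because $b>1$.

On $\M\cap\{\rho\le4R\}$ we have $\varphi-a\Psi\ge3\gamma/4$, while outside $B_{3R}(p)$ we have $\varphi-a\Psi\ge1-C_3$ for some $C_3>0$. Take a smooth $\theta_0:\R^n\to[-C_3,\gamma/2]$, equal to $\gamma/2$ in $B_{2R}(p)$ and to $-C_3$ outside $B_{3R}(p)$, and set
\[
\theta(x,t)=\theta_0(x)-\Lambda(t-T+\tau).
\]
We choose first $\Lambda$ large and then $\tau\le\min\{R^2,T/2,(T''-T)/2\}$ with $\Lambda\tau\le\gamma/8$. For $T-\tau\le t\le T+2\tau$ we then have $\theta\ge0$ and $\La\theta\le0$ in $B_R(p)$, and
\beq\label{outerineq}
\La(G+\theta)+\tfrac12|\pa_tH|\le-1\qquad\text{outside }B_R(p)
\eeq
for the same functions $G$. Indeed, outside $B_R(p)$ all the terms other than $-\Lambda$ are bounded independently of $\Lambda$, $\tau$ and $h$.

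\medskip
\emph{Step 2: the barrier.} Let $t_1,t_2,t_3$ be the first multiples of $h$ which are not smaller than $T-\tau$, $T-r^2$ and $T+\tau$, respectively. Define $a_k=a'$ for $kh=t_2$, and then
\[
a_{k+1}=a_k-\Lambda_1\,r^b\,h\,\big(|(k+1)h-T|+h\big)^{-3/2},
\]
with $\Lambda_1$ a large constant to be chosen. The total decrease is at most $C\Lambda_1r^bh^{-1/2}=C\Lambda_1/|\log h|$, so $a_k\in[a'/2,a']$ for $h$ small. In the step from $kh$ to $(k+1)h$ we use the function
\[
g=\begin{cases}
h\varphi&\text{if }kh<t_1,\\
h(a\Psi+\theta)&\text{if }t_1\le kh<t_2,\\
h(a_{k+1}\sigma^{-b/2}+\theta)&\text{if }t_2\le kh<t_3,\\
-hC_4e^{\Lambda_2t}&\text{if }kh\ge t_3 .
\end{cases}
\]
In the first line $\varphi$ is extended to a smooth function with bounded derivatives on $\R^n\times[0,T-\tau/2]$, equal to $-2\gamma$ at $t=0$. In the last line $\Lambda_2=1+\sup|A|^2$ and $C_4=C_3+\gamma+1+\sup|\pa_tH|$, the suprema being taken over $[T+\tau,T'']$.

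Initially $\{d<g\}\subset E_0$. Whenever $g$ is replaced by the next function, the set $\{d<g\}$ becomes smaller. At time $t_1$ this holds because $\varphi-a\Psi-\theta\ge\min\{1,\gamma/4\}$ on $M_{t_1}$ and both boundaries are within distance $Ch$ of $M_{t_1}$. At all later times the new function is pointwise smaller. Since $g\ge-Ch$, \eqref{goal} follows if we show that the inclusion $\{d<g\}\subset E^{h,k}$ survives each step.

Suppose that it fails for the first time at $t=(k+1)h$. By \eqref{scales}, $g$ satisfies the assumptions of Lemma \ref{onestep} and $|g|\le C\sqrt h|\log h|$. With $x,y,s,m$ as in that lemma, part (i) gives
\beq\label{xy}
|x-y|\le C\sqrt h\,|\log h|=o(r).
\eeq

\medskip
\emph{Step 3: failure away from the singular point.} Assume that $kh\notin[t_2,t_3)$ or $s\ge r$. Then $s\ge r/2$. By the equation for $\varphi$, \eqref{inner}, \eqref{outerineq} and the choice of $C_4,\Lambda_2$, in all four cases
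\[
\La g(y,t)+\tfrac h2\pa_tH(y,t)\le-c\,h\,s^{-b-2}.
\]
By \eqref{xy}, Lemma \ref{onestep} (ii) applies with $\delta=Chs^{-b-1}$. It yields
\[
c\,h\,s^{-b-2}\le C\big(h^2s^{-2b-3}+h^2s^{-5}\big)\le C\,h\,s^{-b-2}\big(hr^{-b-1}+hr^{b-3}\big).
\]
The last factor tends to zero by \eqref{scales}, a contradiction.

\medskip
\emph{Step 4: failure near the singular point.} It remains to consider $kh\in[t_2,t_3)$ and $s<r$. By \eqref{xy}, in $B_{L\sqrt h}(x)\times[t-h,t]$ the function $\sigma$ is comparable with $r^2$, and $\theta$ is nonnegative and constant in space. The inclusion at time $kh$ holds with the coefficient $a_k$, and $|t-T|\le s^2$. Hence in Lemma \ref{onestep} we may take
\beq\label{margin}
\lambda=c\,h\,r^{-b}(a_k-a_{k+1})\ge c\,\Lambda_1\,h^2\,(s^2+h)^{-3/2},
\eeq
with $c$ independent of $\Lambda_1$. If $s<L\sqrt h$, this contradicts part (i) of the lemma when $\Lambda_1$ is large.

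Let $L\sqrt h\le s<r$. Since $g(x,t)\ge c\sqrt h|\log h|$ and $m\le C_2\sqrt h$, we have $d(x,t)>0$. The derivatives of $g$ satisfy the bounds in part (iii), because $hr^{-b-1}\to0$. By \eqref{sigma}, $-(g_t-\Delta_Pg)(x,t)\ge c\,hr^{-b-2}$. Moreover $|x-p|\le Cs|\log h|$ by \eqref{xy}, so that by \eqref{scales}
\[
\frac{|\nabla g(x,t)|^2}{s}\le C\,\frac{(hr^{-b-2}|x-p|)^2}{s}\le C\,hr^{-b-2}\cdot hr^{-b-1}|\log h|^2=o(hr^{-b-2}).
\]
Part (iii) therefore gives $\lambda\le4C_2h^2s^{-3}$, which contradicts \eqref{margin} when $\Lambda_1$ is large. This proves \eqref{goal}.
\end{proof}

\section{Proofs of Theorem \ref{thm2} and Theorem \ref{thm3}}

We shall change $Z$ by adding to $M_0$ a thin ridge. Such a ridge disappears almost at once under the flow, but it leaves a trace of order one in the error field. First we show that the singularity can be preserved by correcting finitely many parameters. Flows with a prescribed conical singularity are constructed in \cite{LZ} by a topological argument, and the idea of combining the spectral decomposition near the singular point with a barrier far from it is taken from there. We need a perturbative version.

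\begin{lemma}\label{stable}
There are $\beta>1$, $t_0\in(T/2,T)$, $N\in\mathbb N$ and an $\R^N$-valued $C^1$ map $\Pi$, defined near $0$ in $C^{2,\alpha}(M_{t_0})$, with $\Pi(0)=0$ and $D\Pi(0)$ mapping $C^\infty(M_{t_0})$ onto $\R^N$, such that the following holds. If $\Pi(y_0)=0$, then the flow starting at time $t_0$ from the normal graph of $y_0$ is, up to time $T$, the normal graph over $M_t$ of a function $y$ with
\[
\textstyle\sum_{j\le2}\rho^{j}|\nabla^jy|\le C\|y_0\|_{C^{2,\alpha}}\,\rho^\beta .
\]
In particular it has a conical singularity at $(p,T)$, modelled on $\Sigma$.
\end{lemma}

\begin{proof}
Fix $\beta\in(1,2)$ different from all the numbers $1-2\mu_i$, and let $1,\dots,N$ be the indices with $1-2\mu_i<\beta$. If $y$ is a Jacobi field of polynomial growth on $\sqrt{-t}\,\Sigma$, then by \eqref{selfsim} its coefficients
\[
y_i(t)=\int_\Sigma y(\sqrt{-t}\,z,t)\,\psi_i(z)\,e^{-|z|^2/4}\,d\Ha^{n-1}
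\]
are constant multiples of $(-t)^{1/2-\mu_i}$.

Choose $e_1,\dots,e_N\in C_c^\infty(\R^n)$ with $\int_\Sigma e_i\psi_je^{-|z|^2/4}=\delta_{ij}$ for $i,j\le N$. Given $r_0>0$, set $t_0=T-r_0^2$ and $\tilde e_i(x)=r_0^\beta e_i((x-p)/r_0)$. For small $r>0$, the surface $r^{-1}(M_{T-r^2}-p)$ contains a normal graph over $\Sigma\cap B_{R(r)}$, where $R(r)\to\infty$ and the $C^1$ norm of the graph tends to zero as $r\to0$. We use it to transplant $y(\cdot,T-r^2)$ to $\Sigma\cap B_{R(r)}$, and denote by $\pi_i^r(y)$ the integral of the resulting function against $\psi_ie^{-|z|^2/4}$.

\medskip
\emph{Step 1: an a priori estimate.} Let $0\le r\le r_0/2$ and let $y$ solve
\beq\label{linear}
\La y=F\quad\text{for }t_0<t<T-r^2,\qquad y(\cdot,t_0)=y_0+\textstyle\sum_i\xi_i\tilde e_i .
\eeq
Assume that $\pi_i^r(y)=0$ for $i\le N$ if $r>0$, and that $y/\rho^\beta$ is bounded if $r=0$. We claim that, if $r_0$ is small, then with $C$ independent of $r$
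\beq\label{apriori}
|\xi|+\sup\rho^{-\beta}|y|\le C\big(\sup\rho^{2-\beta}|F|+\sup\rho^{-\beta}|y_0|\big).
\eeq
Since the $e_i$ are linearly independent on $\Sigma$, it suffices to estimate $y$. If the claim fails, there is a sequence of solutions with $r_0\to0$ and $\sup\rho^{-\beta}|y|=1$, for which the quantity in parentheses tends to zero.

By \eqref{ambient} and $|A|\le C/|x-p|$, the function $W=|x-p|^\beta-\Lambda(T-t)|x-p|^{\beta-2}$ satisfies
\[
\La W\ge|x-p|^{\beta-2},\qquad W\ge\tfrac12|x-p|^\beta\qquad\text{where }|x-p|^2\ge2\Lambda(T-t),
\]
provided $\Lambda$ is large. We may assume that the $\tilde e_i$ vanish in this region at time $t_0$. Comparison with multiples of $W$ shows that $|y|\ge c\rho^\beta$ at some point $(x',t')$ with $|x'-p|^2\le2\Lambda(T-t')$.

Rescale by $(T-t')^{-1/2}$ about $(p,T)$ and divide $y$ by $(T-t')^{\beta/2}$. A subsequence converges locally uniformly, up to the initial and final times if these have finite negative limits, to a nonzero Jacobi field $y^\infty$ on $\sqrt{-t}\,\Sigma$ with $|y^\infty|\le\rho^\beta$. It is defined on an interval with endpoints $-\infty\le t_-<t_+\le0$, and $|y_i^\infty(t)|\le C(-t)^{\beta/2}$.

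The coefficients with $i\le N$ vanish: if $t_+<0$ by the terminal conditions, and if $t_+=0$ by letting $t\to0$. If $t_-=-\infty$, the other coefficients vanish too, as we see by letting $t\to-\infty$. If $t_->-\infty$, then $y^\infty(\cdot,t_-)$ is a combination of the rescaled $e_i$ whose first $N$ coefficients vanish, so it is zero. In all cases $y^\infty=0$, a contradiction.

\medskip
\emph{Step 2: conclusion.} Fix such an $r_0$. Let $X$ and $Y$ be the parabolic H\"older spaces $C^{2+\alpha,1+\alpha/2}$ and $C^{\alpha,\alpha/2}$ on $\M\cap\{t\ge t_0\}$, with norms taken at the scale $\rho$ and weighted by $\rho^{-\beta}$ and $\rho^{2-\beta}$, respectively. For $r>0$, \eqref{apriori} shows that the linear map $\xi\mapsto(\pi_i^r(y))_{i\le N}$ corresponding to $F=0$, $y_0=0$ is injective, hence bijective. Thus for any data $(F,y_0)$ there is a solution of \eqref{linear} satisfying the terminal conditions. Letting $r\to0$, and using \eqref{apriori} and Schauder estimates, we find that
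\[
(y,\xi)\mapsto\big(\La y,\ y(\cdot,t_0)-\textstyle\sum_i\xi_i\tilde e_i\big)
\]
is an isomorphism from $X\times\R^N$ onto $Y\times C^{2,\alpha}(M_{t_0})$.

The normal graph of $y$ moves by mean curvature if and only if $\La y=Q(y)$. Here $\rho\,Q(y)$ is a smooth function of $y/\rho$, $\nabla y$ and $\rho\nabla^2y$, vanishing to second order at zero, with coefficients bounded at the scale $\rho$. Since $\beta>1$, $Q$ is a $C^1$ map from a neighborhood of $0$ in $X$ to $Y$, and $DQ(0)=0$. The inverse function theorem gives, for small $y_0$, a solution $y\in X$ with $y(\cdot,t_0)=y_0+\sum_i\xi_i(y_0)\tilde e_i$ and $\|y\|_X\le C\|y_0\|_{C^{2,\alpha}}$. We set $\Pi(y_0)=\xi(y_0)$. By uniqueness $\Pi(\sum_i\xi_i\tilde e_i)=-\xi$ for small $\xi$, which gives the surjectivity. The last assertion follows from $\beta>1$ and interior estimates.
\end{proof}

The effect of a ridge is measured by a one-dimensional quantity. For $f\in C^\infty_c(\R)$ consider the curve shortening flow of the subgraph of $f$, and set
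\[
\kappa(f)=\int_0^\infty\!\!\int\pa_tH\,d\Ha^1dt .
\]

\begin{lemma}\label{kappa}
There are functions $f$ with arbitrarily small $C^1$ norm such that $\kappa(f)=-\kappa(-f)>0$.
\end{lemma}

\begin{proof}
Let $f=\eps f_1$, where $f_1=\chi*\chi$ with $\chi\in C_c^\infty(\R)$ even and nonzero, so that $\hat f_1\ge0$. The solution of $q_t=q_{xx}/(1+q_x^2)$ with $q(\cdot,0)=f$ satisfies $|q|+|q_x|\le C\eps$. By parabolic estimates, $|\pa_x^jq|\le C_j\eps(1+t+x^2)^{-j/2}$. Thus $\pa_tH$ is integrable, and since $\pa_tH=\Delta H+H^3$ we have $\kappa(f)=\iint H^3$, which is odd in $f$. As $\eps\to0$, $q/\eps$ converges to the solution $q^0$ of the heat equation with datum $f_1$. By dominated convergence,
\[
\frac{\kappa(\eps f_1)}{\eps^3}\to-\int_0^\infty\!\!\int_\R(q^0_{xx})^3\,dx\,dt=\frac1{4\pi^2}\int_{\R^2}\frac{k_1^2k_2^2k_3^2}{k_1^2+k_2^2+k_3^2}\,\hat f_1(k_1)\hat f_1(k_2)\hat f_1(k_3)\,dk_1dk_2>0,
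\]
where $k_3=-k_1-k_2$.
\end{proof}

\begin{proposition}\label{ridge}
Let $\eps,\Theta>0$. For small $\ell>0$ there are flows $(N^\ell_t)_{0\le t<T}$, with a conical singularity at $(p,T)$ modelled on $\Sigma$, which are normal graphs over $M_t$ of smooth functions $\varphi^\ell$ such that:
\begin{itemize}
\item[(i)] $\|\varphi^\ell(\cdot,0)\|_{C^1}<\eps$;
\item[(ii)] $\sup_{t\ge t_*}\rho^{j-1}|\nabla^j\varphi^\ell|\to0$ as $\ell\to0$, for every $j$ and every $t_*>0$;
\item[(iii)] the error field $v^\ell$ of $N^\ell$ satisfies $v^\ell(\cdot,T/2)>\Theta$.
\end{itemize}
The same holds with $v^\ell(\cdot,T/2)<-\Theta$ in (iii).
\end{proposition}

\begin{proof}
Let $t_0$ and $\Pi$ be as in Lemma \ref{stable}. We identify $M_t$ with $M_0$ along normal trajectories. Let $\Gamma\subset M_0$ be a finite union of boundaries of disjoint small geodesic balls, let $z$ be the signed distance from $\Gamma$ in $M_0$, and set $\varrho=(z^2+t+\ell^2)^{1/2}$. Take $f$ with small $C^1$ norm and $\kappa(f)\neq0$.

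\medskip
\emph{Step 1: construction of the flows.} By backward uniqueness for the adjoint equation \cite{LM}, the solution operator $S$ of $\La y=0$ from time $0$ to time $t_0$ has dense range in $C^\infty(M_{t_0})$. Hence there are $\zeta_1,\dots,\zeta_N\in C^\infty(M_0)$ such that the vectors $D\Pi(0)S\zeta_i$ form the standard basis of $\R^N$. For small $\xi\in\R^N$ let $\varphi^{\ell,\xi}$ be the graph function of the flow with initial datum
\[
\ell f(z/\ell)+\textstyle\sum_i\xi_i\zeta_i ,
\]
and let $\varphi^{0,\xi}$ be the one obtained by omitting the first term.

These functions solve a quasilinear parabolic equation $\pa_t\varphi=a^{ij}(\cdot,\varphi,\nabla\varphi)\nabla^2_{ij}\varphi+B(\cdot,\varphi,\nabla\varphi)$ with smooth coefficients and $B(\cdot,0,0)=0$. As long as the $C^1$ norm of $\varphi$ is small, differentiating the equation gives
\[
(\pa_t-a^{ij}\nabla^2_{ij})\big(\varphi^2+|\nabla\varphi|^2\big)\le C\big(\varphi^2+|\nabla\varphi|^2\big),
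\]
since the terms of size $|\nabla\varphi||\nabla^2\varphi|^2$ are absorbed by $-c|\nabla^2\varphi|^2$. So the $C^1$ norm stays small, and the solution exists up to time $t_0$. The local estimates for quasilinear equations \cite{LSU}, applied in cylinders of size comparable with $\varrho$, give $|\nabla^j\varphi^{\ell,\xi}|\le C_j\varrho^{1-j}$ for $j\ge1$. The difference $\varphi^{\ell,\xi}-\varphi^{0,\xi}$ solves a linear parabolic equation with bounded coefficients, which are smooth at the scale $\varrho$. By the maximum principle and Schauder estimates,
\[
|\nabla^j(\varphi^{\ell,\xi}-\varphi^{0,\xi})|\le C_j\,\ell\varrho^{-j}\qquad\text{for }t\le t_0,\ j\ge0,
\]
uniformly in $\xi$. Therefore $\Pi(\varphi^{\ell,\xi}(\cdot,t_0))=\xi+o(|\xi|)+O(\ell)$. By Brouwer's theorem this continuous function of $\xi$ has a zero with $|\xi|\le C\ell$. Let $\varphi^\ell$ be the corresponding solution, continued up to time $T$ by Lemma \ref{stable}. Then
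\beq\label{ridgeest}
|\nabla^j\varphi^\ell|\le C_j\,\ell\varrho^{-j}\qquad\text{for }t\le t_0 .
\eeq
Property (i) holds if $f$ is small enough, and (ii) follows from \eqref{ridgeest}, Lemma \ref{stable} and interior estimates.

\medskip
\emph{Step 2: the limit of the error field.} We work in $[0,T/2]$ and compare quantities on $N^\ell_t$ and $M_t$ at corresponding points. By \eqref{ridgeest},
\beq\label{diffs}
|A_{N^\ell}-A_M|\le C\ell\varrho^{-2},\qquad|\pa_tH_{N^\ell}-\pa_tH_M|\le C\ell\varrho^{-4},
\eeq
while the normals and the area elements differ by at most $C\ell/\varrho$. Moreover, for $R\ge1$,
\beq\label{tails}
\iint_{\{\varrho\ge R\ell\}}\ell\varrho^{-4}\,d\Ha^{n-1}dt\le\frac CR,\qquad\int_{(R-1)\ell^2}^{T/2}\frac{\ell^2\,dt}{(t+\ell^2)^2}\le\frac1R .
\eeq
Hence $\int\sup|A_{N^\ell}|^2dt$ and $\iint|\pa_tH_{N^\ell}|$ are bounded uniformly in $\ell$. By \eqref{vw} and Gronwall's lemma, so is $\sup_t\int|v^\ell|$.

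After rescaling by $1/\ell$ about a point of $\Gamma$ at time zero, the flows $N^\ell$ converge locally smoothly to the graphical flow with initial datum $f(x_1)$. By uniqueness this is the product of $\R^{n-2}$ with the curve shortening flow of Lemma \ref{kappa}. If the base points satisfy $|z|/\ell\to\infty$, the limit is a plane. In both cases $|A|^2=H^2$ in the limit.

Let $K$ be a smooth solution on $M_t$, $0\le t\le T/2$, of the adjoint equation
\[
\La^*K:=\pa_tK+\Delta K+(|A|^2-H^2)K=0,
\]
and extend it smoothly to the ambient space. Integrating by parts on $N^\ell_t$ we get
\beq\label{duality}
\int_{N^\ell_{T/2}}v^\ell K=\int_0^{T/2}\!\!\int_{N_t^\ell}v^\ell\,\La^*_{N^\ell}K-\frac12\int_0^{T/2}\!\!\int_{N_t^\ell}K\,\pa_tH .
\eeq
By \eqref{diffs},
\[
\sup_{N_t^\ell}|\La^*_{N^\ell}K|\le\frac{C\ell}{t+\ell^2}+\frac{C\ell^2}{(t+\ell^2)^2}.
\]
For $t\le R\ell^2$ this supremum is in fact $o(\ell^{-2})$, because $|A|^2=H^2$ in the blow-up limits. By \eqref{tails} its integral in time tends to zero, and so does the first term on the right of \eqref{duality}.

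In the last term we subtract the corresponding integral on $M_t$. By \eqref{diffs} and \eqref{tails} the region $\{\varrho\ge R\ell\}$ contributes at most $C/R+o(1)$. In the region $\{\varrho\le R\ell\}$ we pass to the blow-up limit. Letting $\ell\to0$ and then $R\to\infty$, we obtain
\[
\lim_{\ell\to0}\int_{N^\ell_{T/2}}v^\ell K=\int_{M_{T/2}}vK-\frac{\kappa(f)}2\int_\Gamma K(\cdot,0)\,d\Ha^{n-2}.
\]
The terminal value of $K$ is arbitrary, and the functions $v^\ell(\cdot,T/2)$ are bounded in $C^1$ by interior estimates. Therefore
\[
v^\ell(\cdot,T/2)\to v(\cdot,T/2)-\tfrac12\kappa(f)\,y_\Gamma(\cdot,T/2)\qquad\text{uniformly},
\]
where $y_\Gamma$ is the Jacobi field whose initial datum is the restriction of $\Ha^{n-2}$ to $\Gamma$.

The fundamental solution of $\La$ is positive on each connected component of the flow. Thus $y_\Gamma(\cdot,T/2)$ is as large as we wish, provided $\Gamma$ has large measure in each component of $M_0$. This is achieved by taking many small balls, and it does not affect the smallness required of $f$. By Lemma \ref{kappa} the sign of $\kappa(f)$ is at our disposal, and (iii) follows with either sign.
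\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Apply Proposition \ref{ridge} with $\Theta=C_*$, once for each sign. For $\ell$ small the two flows are $\eps_*$-close to $(M_t)_t$ on $[T/2,T)$, and Proposition \ref{Zexists} gives the signs of $Z$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
By \cite{IW} there is a closed connected surface $M_0\subset\R^3$ whose flow has exactly one singular point $(p,T)$ at the first singular time, with a multiplicity one asymptotically conical tangent flow, and whose level-set flow fattens at time $T$. By Proposition \ref{outer} (i), every flow with a conical singularity modelled on the same shrinker fattens at its singular time. Let $\eps_*$ and $C_*$ be the constants given by Proposition \ref{Zexists} for $(M_t)_t$.

Proposition \ref{ridge} provides a flow $(M_t')_t$, which is $\eps_*/2$-close to $(M_t)_t$ on $[T/2,T)$ and whose error field is larger than $C_*$ at time $T/2$. The error field depends continuously on the starting time. Hence we can fix $t_*\in(0,T/2)$ such that the error field of $M'$ started at time $t_*$ is also larger than $C_*$ at time $T/2$.

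We now apply Proposition \ref{ridge} to $(M'_t)_t$ with the opposite sign, and obtain flows $N^\ell$ whose error fields, started at time $0$, are smaller than $-C_*$ at time $T/2$. By (ii), $N^\ell$ converges smoothly to $M'$ on $[t_*,T/2]$. So for $\ell$ small the error field of $N^\ell$ started at time $t_*$ is larger than $C_*$ at time $T/2$, and $N^\ell$ is $\eps_*$-close to $(M_t)_t$ on $[T/2,T)$.

Fix such an $\ell$ and let $E_t$, $t<T$, be the set enclosed by $N_t^\ell$. By Proposition \ref{Zexists},
\[
Z(E_0)<0<Z(E_{t_*}).
\]
The two initial sets have the same extremal flows, by the semigroup property of the level-set flow. Theorem \ref{thm1} shows that the flat flow starting from $E_0$ is the innermost one and that the flat flow starting from $E_{t_*}$ is the outermost one. These differ by a set of positive measure at every time in $(T,T')$, if $T'$ is close enough to $T$.
\end{proof}

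\end{document}
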